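# The relative Manin–Mumford conjecture for curves in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when a section of an abelian scheme over a curve in characteristic $p$ is torsion at infinitely many parameters. This is the positive-characteristic counterpart of the theorem of Masser and Zannier. We also prove the corresponding Bogomolov statement when the section generates an abelian variety with an elliptic quotient.

## 1. Introduction

Let $\Omega$ be an algebraically closed field of characteristic $p>0$. Let $C$ be a smooth irreducible curve over $\Omega$, let $\mathcal A\to C$ be an abelian scheme, and let $P$ be a section. Any curve in any abelian scheme gives such a section after base change. Put
$$\operatorname{Tor}(P)=\{c\in C(\Omega): P(c)\text{ is torsion}\}.$$
Let $\mathbb K$ be an algebraic closure of $\Omega(C)$, and put $A=\mathcal A_{\mathbb K}$. Let $A_P$ be the identity component of the Zariski closure of $\mathbb ZP$ in $A$.

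We say that $P$ **descends** to an algebraically closed subfield $E\subset\mathbb K$ if $nP=\psi(P_0)$ for some $n\ge1$, some abelian variety $A_0/E$, some $P_0\in A_0(E)$ and some homomorphism $\psi:(A_0)_{\mathbb K}\to A$.

**Theorem A.** *The set $\operatorname{Tor}(P)$ is infinite if and only if one of the following holds.*

1. *$P$ is torsion.*
2. *$\dim A_P=1$, and $P$ does not descend to $\Omega$.*
3. *$P$ descends to $\overline{\mathbb F_p(\tau)}$ for some $\tau\in\mathbb K\setminus\Omega$.*

Cases 1 and 2 are the ones that occur in characteristic zero. Case 3 says that, up to isogeny, the section comes from a curve over a finite field. There is no restriction on $p$, on the $p$-rank, on the reduction of $A$, or on the orders of the torsion points.

**Theorem B.** *Let $\Omega=\overline{\mathbb F_p(t)}$, and let $\hat h$ be the fibrewise Néron–Tate height of a symmetric relatively ample line bundle. Suppose that $A_P$ has an elliptic curve as a quotient. If $\operatorname{Tor}(P)$ is finite, then $\{c:\hat h(P(c))<\varepsilon\}$ is finite for some $\varepsilon>0$.*

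This covers all curves in fibre products of elliptic schemes. The original problem of Masser and Zannier has the following answer.

**Corollary C.** *Let $p$ be odd and let $\alpha\ne\beta$ lie in $\Omega\setminus\{0,1\}$. The points with abscissae $\alpha,\beta$ on $y^2=x(x-1)(x-\lambda)$ are both torsion for infinitely many $\lambda\in\Omega$ if and only if $\alpha,\beta\in\overline{\mathbb F}_p$.*

### Previous results

In characteristic zero, the theorem for curves is due to Masser–Zannier [MZ1, MZ2] and Corvaja–Masser–Zannier [CMZ]. Gao–Habegger [GaH] proved it in all dimensions, and [ND] treats semiabelian schemes. The Bogomolov statement for products of elliptic schemes is due to DeMarco–Mavraki [DM] and Kühne [Kü]. All these proofs use complex analysis.

In characteristic $p$, the Manin–Mumford and Bogomolov problems are solved for subvarieties of a single abelian variety [PR, Sc, XY]. Lin–Lu–Yap [LLY] prove uniform height gaps for positive-dimensional subvarieties. These results do not treat a single point in a varying abelian variety. Simultaneous torsion or preperiodicity has been treated for some families of Drinfeld modules [GhH], for $x^d+\lambda$ [Gh], and for $f(x)+\lambda$ with $f\in\overline{\mathbb F}_p[x]$ [LN].

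To my knowledge, Theorems A and B are new even for the square of the Legendre family. I do not treat higher-dimensional subvarieties, or small points when there is no elliptic quotient.

### Method

We use Ghioca's idea [Gh] for avoiding complex analysis. First apply equidistribution. Then go to a place where the data are not integral, and compare valuations and leading terms at well-chosen parameters.

Here the non-integral data are the periods of a degenerating abelian variety. Equidistribution lets us choose torsion parameters with nearly prescribed valuations. Two further arguments are needed. A $p$-adic compactness lemma turns relations at these parameters into identities, which force the periods to be monomials. Monomial periods then produce an isogeny that is incompatible with heights.

The core is the following statement.

**Theorem D.** *Let $k$ be algebraically closed of characteristic $p$, and let $U$ be a smooth irreducible surface over $k$. Let $P$ be a section of an abelian scheme over $U$, with $\dim A_P\ge2$. If $P$ is torsion on infinitely many irreducible curves of $U$, then $P$ descends to an algebraically closed subfield of $\overline{k(U)}$ of transcendence degree one over $k$.*

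## 2. Heights on a surface

In §§2–6, $k$ is algebraically closed of characteristic $p$, and $F$ is the function field of a surface over $k$. Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$ over $F$, and let $P\in A(F)$. Let $\mathcal L$ be the pullback of the Poincaré bundle by $(1,\theta)$. It is symmetric, ample and rigidified.

A **model** is a smooth projective surface $X$ with function field $F$, together with a simple normal crossings divisor $D$, such that:

- $A$ extends to a semiabelian scheme $\mathcal G/X$;
- over $U=X\setminus D$, the scheme $\mathcal G$ is abelian and $P$ is a section.

A model exists after a finite extension of $F$. Indeed, choose a level structure of level at least $3$ and prime to $p$. Then resolve the rational map to a projective toroidal compactification of the moduli space, which carries a semiabelian scheme [FC, IV.6.7, V.5.8]. Blow-ups of models at closed points are models.

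Fix a model. Since $\mathcal G$ is regular with irreducible fibres, $\mathcal L$ has a unique rigidified extension to $\mathcal G$, and $[n]^*\mathcal L\simeq\mathcal L^{n^2}$. This extension is relatively ample [Ra, XI.1.13]. Choose $a\ge1$ and an ample $H$ on $X$ such that $\mathcal L^a\otimes H$ gives an immersion $\mathcal G\hookrightarrow\mathbb P^\nu$. We also write $H$ for its pullbacks.

Let $Z\not\subset D$ be an irreducible curve, and let $Q\in\mathcal G(k(Z))$. Write $h_Z(Q)$ for the degree of $Q^*\mathcal O(1)$ on the normalization of $Z$. The Néron–Tate height is $\hat h_Z(Q)=\lim_j h_Z(2^jQ)/(a4^j)$.

**Lemma 2.1** (Silverman–Tate [Si]). *There is a constant $c$ such that $|h_Z(Q)-a\hat h_Z(Q)|\le c\,H\cdot Z$ for all such $Z$ and $Q$.*

*Proof.* Normalize the closure of the graph of $[2]$ on $\mathcal G_U$ in $X\times\mathbb P^\nu\times\mathbb P^\nu$. On this variety, $p_2^*\mathcal O(1)-4p_1^*\mathcal O(1)+3H$ is trivial over $U$. It is therefore represented by a divisor lying between the pullbacks of $-c_1D$ and $c_1D$, for some $c_1$. Hence $|h_Z(2Q)-4h_Z(Q)|\le c_2\,H\cdot Z$. Now telescope. ∎

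Call a closed point of $X$ **bad** if no positive multiple of $P$ extends to a section of $\mathcal G$ near it. Such points are the source of height jumping; compare [Ho].

The Néron models at the generic points of $D$ have finite component groups. So there are finitely many bad points, and for sufficiently divisible $n$ the point $nP$ is a section of $\mathcal G$ away from them. Line bundles on $X$ extend uniquely across finite sets, so we may define
$$M=M_X(P)=n^{-2}(nP)^*\mathcal L\in\operatorname{Pic}(X)_{\mathbb Q}.$$
This class does not depend on $n$. It has the following properties.

**(M1)** If $Z\not\subset D$ contains no bad point, then $M\cdot Z=\hat h_Z(P)$. This follows from $h_Z(nP)=(an^2M+H)\cdot Z$.

**(M2)** The map $nP:X\dashrightarrow\mathbb P^\nu$ is given by a linear system of class $an^2M+H$ with finite base locus. So this class is nef. Letting $n\to\infty$ shows that $M$ is nef.

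**(M3)** For a generically finite morphism $\pi:X'\to X$ of smooth projective surfaces, $\pi_*M_{X'}(\pi^*P)=(\deg\pi)M$. Indeed, $M_{X'}(\pi^*P)$ and $\pi^*M$ agree away from the preimage of a finite set.

**(M4)** If $X\to Y$ is a surjection onto a curve and $M$ has degree zero on the fibres, then $P$ descends to $\overline{k(Y)}$. Indeed, the generic fibre avoids the bad points. As in (M1), $P$ has Néron–Tate height zero over a normalized component of the geometric generic fibre. By the Lang–Néron theorem, a point of height zero has a multiple in the image of the Chow trace [Co, §9].

We need the following form of equidistribution. Its proof by the Hodge index theorem is in the spirit of [YZ].

**Proposition 2.2.** *Let $Z_i\not\subset D$ be distinct irreducible curves, put $d_i=H\cdot Z_i$, and suppose that $\hat h_{Z_i}(P)/d_i\to0$. Let $X'\to X$ be a composite of point blow-ups. Let $Z_i'$ be the strict transforms, and put $M'=M_{X'}(P)$. Then, as real numerical classes on $X'$,*
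$$(M\cdot H)\,Z_i'/d_i\longrightarrow M'.$$

*Proof.* Every iterated blow-up of $X$ has an ample class $bH-\Delta$ with $\Delta$ effective and exceptional. Hence the strict transforms of the $Z_i$, divided by $d_i$, form a bounded sequence of numerical classes on it. Every limit point is nef, because the curves are distinct and irreducible. Let $\zeta$ be a limit point on $X'$. We must show that $M'\equiv(M\cdot H)\zeta$.

For sufficiently divisible $n$, choose a blow-up $X_n\to X'$ on which $nP$ defines a morphism to $\mathbb P^\nu$. The class $L_n=(nP)^*\mathcal O(1)/(an^2)$ is nef. Its pushforward to $X'$ is $M'+H/(an^2)$. Choose a limit point $\zeta_n$ on $X_n$ whose pushforward is $\zeta$. Lemma 2.1 gives $L_n\cdot\zeta_n\le c/(an^2)$.

Put $b_n=L_n\cdot H$, so that $b_n\to M\cdot H$. Since $L_n$ and $\zeta_n$ are nef,
$$(L_n-b_n\zeta_n)^2\ge-2b_nc/(an^2).$$
Pushforward under a blow-up does not decrease self-intersection. Letting $n\to\infty$, we find that $\delta=M'-(M\cdot H)\zeta$ satisfies $\delta^2\ge0$. Also $\delta\cdot H=0$ and $H^2>0$. The Hodge index theorem gives $\delta\equiv0$. ∎

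## 3. The case without bad points

**Proposition 3.1.** *Suppose that $X$ has no bad point and that $P$ is torsion on infinitely many irreducible curves $Z_i\not\subset D$. Then $P$ descends to a field of transcendence degree one over $k$.*

*Proof.* If $M\equiv0$, resolve any nonconstant rational function on $X$. Since there are no bad points, $M_{X'}(P)$ is the pullback of $M$ to the resolution $X'$, and (M4) applies.

Suppose that $M\not\equiv0$. We use an argument of Totaro [To]. By the Hodge index theorem, a class $\delta$ with $\delta\cdot M=0$ and $\delta^2\ge0$ is proportional to $M$.

By (M1), $M\cdot Z_i=0$. Any sufficiently large finite set of the $Z_i$ satisfies a numerical relation $\Delta\equiv\Delta'$, where $\Delta,\Delta'$ are nonzero effective divisors without common components. Then $\Delta^2=\Delta\cdot\Delta'\ge0$. So $\Delta$ is a positive multiple of $M$, and $M^2=0$.

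Using three disjoint sets of indices, we obtain effective divisors $\Delta_1,\Delta_2,\Delta_3$ proportional to $M$ and without common components. They are pairwise disjoint because $M^2=0$. After scaling, $\Delta_1-\Delta_2$ is algebraically trivial. Its class lies in the kernel of the restriction map
$$\operatorname{Pic}^0(X)_{\rm red}\longrightarrow\prod_j\operatorname{Jac}(C_j),$$
where the $C_j$ are the normalized components of $\Delta_3$.

If this kernel is finite, then $n\Delta_1\sim n\Delta_2$ for some $n\geq1$. These two divisors span a base-point-free pencil, and (M4) applies.

Otherwise the kernel contains a nonzero abelian subvariety. Dualizing gives a nonconstant morphism from $X$ to an abelian variety which contracts every $C_j$. The pullback of an ample class is nef and orthogonal to $M$. So it is proportional to $M$ and has square zero. The image of $X$ is therefore a curve, and (M4) applies again. ∎

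## 4. Uniformization at a boundary point

Let $s\in D$ be a closed point. Write $R=\widehat{\mathcal O}_{X,s}=k[[x,y]]$, where $x,y$ are local parameters on $X$ and $D$ has equation $f=x$ or $f=xy$. A **branch** is a local $k$-homomorphism $\gamma:R\to k[[z]]$ with $\gamma(f)\ne0$. It gives an abelian variety $A_\gamma$ over $k((z))$ and a point $P_\gamma$.

We use the following facts from the theory of degenerations [Mu], [FC, Chapters II–III], [BL].

**(U1)** There is an extension $0\to T\to G\to B\to0$ over $R$, with $T$ a split torus and $B$ an abelian scheme, which has the same formal completion as $\mathcal G_R$. In particular $G(R)=\mathcal G(R)$, and likewise over $k[[z]]$ along any branch. There are a lattice $\Lambda$ of rank $\dim T$ and a period homomorphism $\iota:\Lambda\to G(R[1/f])$. The polarization identifies $\Lambda$ with the dual of the cocharacter lattice $N$ of $T$.

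**(U2)** Along any branch, these data give the polarized Raynaud uniformization $A_\gamma^{\rm an}=G_\gamma^{\rm an}/\gamma\iota(\Lambda)$. On $G(k[[z]])$, the quotient map is the identification in (U1). The valuation map $\Lambda\to N$ is a symmetric positive definite form. Its determinant is the order of the component group of the Néron model.

**(U3)** Mumford's construction gives a separated $R$-scheme $\widetilde{\mathcal Y}\supset G$, locally of finite type, which equals $G$ over $R[1/f]$. It also gives a projective $R$-scheme $\mathcal Y\supset\mathcal G_R$. The formal completion of $\widetilde{\mathcal Y}$ is an étale $\Lambda$-torsor over that of $\mathcal Y$. Along any branch, the induced map on $k[[z]]$-points is the quotient map in (U2).

**Lemma 4.1.** *There is $u\in G(R[1/f])$ such that $\gamma(u)$ lifts $P_\gamma$ for every branch $\gamma$.*

*Proof.* After a sequence of point blow-ups $S\to\operatorname{Spec}R$, the section $P$ extends to a morphism $S\to\mathcal Y$. The reduced closed fibre of $S$ is a point or a tree of projective lines. Every étale $\Lambda$-torsor on it is trivial. So the formal completion of $S\to\mathcal Y$ lifts to that of $\widetilde{\mathcal Y}$.

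The lift lands in a quasi-compact open subscheme, and $S$ is proper over $R$. It therefore algebraizes to a morphism $S\to\widetilde{\mathcal Y}$ (EGA III, 5.4.1). Let $u$ be its restriction over $R[1/f]$. Every branch lifts to $S$, so (U3) gives the assertion. ∎

Put $\Lambda^+=\Lambda\oplus\mathbb Z$, and extend $\iota$ by $\iota(0,1)=u$. We write $G$ additively, and write $e\otimes h$ for the value of a cocharacter $e\in N$ at a unit $h$.

Since $R$ is regular, $B(R[1/f])=B(R)$ [BLR, 8.4/6]. The map $G(R)\to B(R)$ is surjective because $T$ is split and $R$ is local. Hence there is a unique decomposition
$$\iota(\lambda)=\mu(\lambda)+Q_1\lambda\otimes x+Q_2\lambda\otimes y,\tag{4.1}$$
with homomorphisms $\mu:\Lambda^+\to G(R)$ and $Q_1,Q_2:\Lambda^+\to N$. If $f=x$, then $Q_2=0$. By (U2), the restriction of $w_1Q_1+w_2Q_2$ to $\Lambda$ is positive definite for all positive integers $w_1,w_2$.

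**Lemma 4.2.** *If $s$ is bad, then $\ker Q_1\cap\ker Q_2=0$. In particular, every bad point is a crossing point of $D$.*

*Proof.* By positive definiteness, a nonzero element $\lambda$ of the intersection has last coordinate $n\neq0$. Then $\iota(\lambda)\in G(R)=\mathcal G(R)$. This section agrees with $nP$ along every branch, so it equals $nP$. By faithful flatness, $nP$ extends over $\mathcal O_{X,s}$, and $s$ is not bad. If $f=x$, the intersection is nonzero by a rank count. ∎

At a crossing point, the **slope** of a branch is $\operatorname{ord}\gamma(x)/\operatorname{ord}\gamma(y)$. Call $\gamma$ a **torsion branch** if $P_\gamma$ is torsion.

**Proposition 4.3.** *Suppose that $s$ is bad and that $P$ is torsion on infinitely many irreducible curves $Z_i\not\subset D$. Then $M\not\equiv0$, and the slopes of the torsion branches at $s$ are dense in $(0,\infty)$.*

*Proof.* Let $I\subset(0,\infty)$ be an open interval. By repeatedly blowing up crossing points above $s$, we obtain a model $X'$ with three consecutive exceptional curves whose monomial valuations have slopes in $I$. Let $C_w$ be the middle one, with coprime weights $(w_1,w_2)$. The function $x^{w_2}/y^{w_1}$ is a coordinate on $C_w$.

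Choose $\lambda\in\ker(w_1Q_1+w_2Q_2)$ whose last coordinate $n>0$ is sufficiently divisible. Then $Q_1\lambda=w_2e$ and $Q_2\lambda=-w_1e$ for some $e\in N$. Lemma 4.2 gives $e\ne0$. By (4.1),
$$\iota(\lambda)=\mu(\lambda)+e\otimes(x^{w_2}/y^{w_1}).$$
Evaluate this on the branches $x=\alpha z^{w_1}$, $y=\beta z^{w_2}$ with $\alpha,\beta\in k^*$. We see that $nP$ sends the general point $\zeta\in C_w$ to $\mu(\lambda)(s)+e\otimes\zeta\in\mathcal G_s(k)$. So $nP$ is nonconstant on $C_w$.

By (M2), $(an^2M'+H)\cdot C_w>0$. Since $H\cdot C_w=0$, we get $M'\cdot C_w>0$. Proposition 2.2 now shows that $M\cdot H\neq0$, and that $Z_i'$ meets $C_w$ for large $i$. A point of the normalization of $Z_i'$ above the intersection gives a torsion branch with slope in $I$. ∎

## 5. From special parameters to identities

Let $\gamma_i$ be branches at a crossing point whose slopes converge to $\sqrt2$.

**Lemma 5.1.** *Let $J$ be $\mathbb G_m$ or an abelian scheme over $R$, and let $\Gamma\subset J(R)$ be a finitely generated subgroup. For all large $i$, the map $\gamma_i:\Gamma_{\mathbb Q}\to J(k[[z]])_{\mathbb Q}$ is injective.*

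*Proof.* Normalize the valuation on $k[[z]]$ by $v_i=\operatorname{ord}/\operatorname{ord}\gamma_i(y)$. We may assume that $v_i(\gamma_ix)\ge1$. A nonzero $h\in R$ has a unique monomial of least weight for the weights $(\sqrt2,1)$. The same monomial is the unique one of least weight for all nearby weights. Therefore
$$v_i(\gamma_ih)\text{ has a finite limit, for every nonzero }h\in R.\tag{5.1}$$

Let $\mathcal I$ be the ideal of the zero section in an affine neighbourhood of it in $J$. For a point $b\in J(k[[z]])$ over $\gamma_i$ which reduces to zero, let $v_i(b)$ be the valuation of the ideal $b^*\mathcal I$. For an integer $c\ge1$, put
$$J_i^c=\{b:v_i(b)\ge c\},\qquad J^c=\ker\big(J(R)\to J(R/(x,y)^c)\big).$$
Multiplication by $p$ is zero on the Lie algebra. Hence $v_i(pb)\ge2v_i(b)$ and $pJ^c\subset J^{2c}$. So these groups are $\mathbb Z_p$-modules, and $\gamma_i:J^c\to J_i^c$ is $\mathbb Z_p$-linear.

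We first find $c$ such that $J_i^c$ is torsion-free for all large $i$. The scheme $J[p]$ has finite generic fibre. So there are $j\ge1$ and a function $h\notin\mathcal I$ such that $h\mathcal I^j$ lies in the ideal of $J[p]$. Let $h_0\in R\setminus\{0\}$ be the restriction of $h$ to the zero section.

If $b\ne0$ reduces to zero and $pb=0$, then $b^*h=0$. Since $h-h_0\in\mathcal I$, this gives $v_i(b)\le v_i(\gamma_ih_0)$. By (5.1), any sufficiently large $c$ works. Fix one.

Let $\Gamma_0\subset\Gamma$ consist of the elements with torsion image in $J(k)$. Only these can become torsion along a branch. Choose $n\ge1$ with $n\Gamma_0\subset J^c$. Let $\Sigma$ be the $\mathbb Z_p$-span of $n\Gamma_0$, a finitely generated $\mathbb Z_p$-module. It suffices to prove that $\gamma_i$ is injective on $\Sigma$ for large $i$.

Suppose that $\gamma_i(\sigma_i)=0$ with $0\ne\sigma_i\in\Sigma$, for infinitely many $i$. As $J_i^c$ is torsion-free, we may divide by powers of $p$ and assume that $\sigma_i\notin p\Sigma$. The set $\Sigma\setminus p\Sigma$ is compact, so along a subsequence $\sigma_i\to\sigma\ne0$. Then $\sigma-\sigma_i\in p^{j_i}\Sigma$ with $j_i\to\infty$. Hence
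$$v_i(\gamma_i\sigma)\ge2^{j_i}c\longrightarrow\infty.$$
This contradicts (5.1), applied to a nonzero element of $\sigma^*\mathcal I$. ∎

## 6. Excluding bad points

**Proposition 6.1.** *Let $X$ be a model with a morphism to a toroidal compactification, as in §2. Suppose that $g\ge2$, that $\mathbb ZP$ is Zariski dense in $A$, and that $P$ is torsion on infinitely many irreducible curves not contained in $D$. Then $X$ has no bad point.*

*Proof.* Suppose that $s$ is bad. By Proposition 4.3, there are torsion branches $\gamma_i$ at $s$ with distinct slopes converging to $\sqrt2$. Write these slopes as $-t_i$.

**Step 1: valuations.** The pencil $Q_2-tQ_1:\Lambda^+_{\mathbb Q}\to N_{\mathbb Q}$ has a one-dimensional kernel for every rational $t<0$. Its kernel over $\mathbb Q[t]$ is generated by a vector with coprime entries,
$$\lambda(t)=\lambda_0+\lambda_1t+\dots+\lambda_mt^m,\qquad\lambda_m\ne0.$$
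Lemma 4.2 gives $m\ge1$. Put $e_j=Q_1\lambda_j$ for $j<m$. Comparing coefficients gives
$$Q_2\lambda_0=0,\qquad Q_2\lambda_{j+1}=Q_1\lambda_j=e_j,\qquad Q_1\lambda_m=0.\tag{6.1}$$

Let $V$ be the span of the $\lambda_j$, and let $W$ be the span of the $e_j$. We argue as in Kronecker's theory of pencils. The restricted pencil $V\to W$ has generic rank $\dim V-1$. By Cramer's rule, it has a nonzero polynomial kernel vector of degree at most $\dim V-1$. Therefore
$$m\le\dim V-1\le\dim W\le m.$$
So the $\lambda_j$ form a basis of $V$, and the $e_j$ form a basis of $W$. Put $e(t)=Q_1\lambda(t)=\sum_{j<m}e_jt^j$.

**Step 2: unit parts.** In this step all groups are tensored with $\mathbb Q$. Since $P_{\gamma_i}$ is torsion, $\gamma_i\iota$ kills a nonzero element of $\Lambda^+_{\mathbb Q}$. Taking valuations shows that this element is a multiple of $\lambda(t_i)$. By (4.1),
$$\gamma_i\mu(\lambda(t_i))=-e(t_i)\otimes\gamma_i(xy^{t_i}).\tag{6.2}$$

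The right side has zero image in $B$. Apply Lemma 5.1 to the image of $\mu(\Lambda^+)$ in $B(R)$. It shows that $\mu(\lambda(t_i))\in T(R)_{\mathbb Q}$ for large $i$.

Choose a finitely generated subgroup $\Gamma\subset R^*$ with $\mu(\Lambda^+)\cap T(R)\subset N\otimes\Gamma$. For large $i$, Lemma 5.1 shows that $\gamma_i$ is injective on $\Gamma_{\mathbb Q}$. It is then injective on $(N_{\mathbb Q}/\mathbb Qe(t_i))\otimes\Gamma_{\mathbb Q}$. So (6.2) gives
$$\mu(\lambda(t_i))\in e(t_i)\otimes\Gamma_{\mathbb Q}\quad\text{for all large }i.\tag{6.3}$$

These $\lambda(t_i)$ span $V$. Hence $\mu(\lambda(t))=\sum_{j<m}e_j\otimes f_j(t)$, where the $f_j$ are polynomials of degree at most $m$ with coefficients in the vector space $\Gamma_{\mathbb Q}$. By (6.3), $f_j(t)=t^jf_0(t)$ for infinitely many $t$, and hence identically. The case $j=m-1$ gives $\deg f_0\le1$.

Let $\rho_1$ and $\rho_2$ be the constant and linear coefficients of $f_0$. Since $te(t)=Q_2\lambda(t)$, we obtain
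$$\iota(\lambda)=Q_1\lambda\otimes(x\rho_1)+Q_2\lambda\otimes(y\rho_2)\qquad(\lambda\in V).\tag{6.4}$$

**Step 3: $m=g$.** Fix a branch $\gamma$ which is injective on $\mathcal O_{X,s}$. For example, send $x$ to $z$, and send $y$ to a series in $zk[[z]]$ that is transcendental over $k(z)$. Then $A_\gamma$ is a base change of $A$.

Let $T_W\subset T$ be the subtorus defined by $W$. By positive definiteness, $\lambda(t_i)\notin\Lambda_{\mathbb Q}$. So $V\cap\Lambda_{\mathbb Q}$ has dimension $m$. By (6.4), some rank $m$ sublattice $\Lambda_0\subset V\cap\Lambda$ is mapped by $\iota$ into $T_W$. Also, some lift of a positive multiple $nP$ lies in $T_W$.

The valuation map is injective on $\Lambda_0$. Hence $T_W^{\rm an}/\gamma\iota(\Lambda_0)$ is a proper rigid group of dimension $m$. Its image in $A_\gamma^{\rm an}$ is algebraic, by the proper mapping theorem and GAGA. This image contains all multiples of $nP_\gamma$, which are Zariski dense. So $g\le m\le\dim T\le g$.

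Thus $m=g$, $G=T$ and $V=\Lambda^+_{\mathbb Q}$. Clear denominators and torsion in (6.4). We obtain $\kappa\ge1$, $\xi\in x^\kappa R^*$ and $\eta\in y^\kappa R^*$ such that
$$\kappa\,\iota(\lambda)=Q_1\lambda\otimes\xi+Q_2\lambda\otimes\eta\qquad(\lambda\in\Lambda^+)\tag{6.5}$$
holds exactly in $T(R[1/xy])$.

**Step 4: the moduli map of $X$ is generically finite.** The map is not constant, because $\mathcal G_s$ is a torus. Suppose that its image is a curve, with normalization $Y$. Then $\mathcal G$ is pulled back from $Y$, and the fibre of $X\to Y$ through $s$ lies in $D$. So a uniformizer of $Y$ at the image of $s$ pulls back to a unit times $x^\alpha y^\beta$, with $(\alpha,\beta)\neq(0,0)$.

Valuations of periods are multiplied by the ramification index under base change. By (U2), there is therefore a constant $c>0$ such that
$$\det\big((w_1Q_1+w_2Q_2)|_\Lambda\big)=c\,(\alpha w_1+\beta w_2)^g$$
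for all positive integers $w_1,w_2$.

The symmetric forms $Q_1|_\Lambda$ and $Q_2|_\Lambda$ are simultaneously diagonalizable over $\mathbb R$, because their sum is positive definite. The identity thus forces $\beta Q_1-\alpha Q_2$ to vanish on $\Lambda$. This map then has rank at most one on $\Lambda^+$. But by (6.1) its rank is $m=g\ge2$, a contradiction.

Let $\omega=\det(\operatorname{Lie}\mathcal G)^\vee$. A positive power of $\omega$ is the pullback of an ample bundle on the minimal compactification [FC, V.2]. Consequently $\omega^2>0$.

**Step 5: an isogeny.** Fix a prime $\ell\ne p$. The ring $R$ is finite over the power series ring $k[[\xi,\eta]]$. So the homomorphism defined by
$$\xi\mapsto\gamma(\xi)^\ell,\qquad\eta\mapsto\gamma(\eta)^\ell$$
extends to a homomorphism $\gamma'$ from $R$ to the ring of integers of a finite extension of $k((z))$. This ring is again a power series ring over $k$, so $\gamma'$ is a branch. We work over this finite extension.

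Let $\kappa_0$ be the prime-to-$p$ part of $\kappa$. A field of characteristic $p$ has no nontrivial $p$-th root of unity. Hence (6.5) gives
$$\kappa_0\,\gamma'\iota=\ell\kappa_0\,\gamma\iota\quad\text{on }\Lambda^+.$$
Multiplication by $\ell\kappa_0$ on $T$ therefore induces an isogeny $\varphi:A_\gamma\to A_{\gamma'}$, which acts as $\kappa_0$ on $\Lambda$. Both polarizations come from the same identification of $\Lambda$ with $N^\vee$. It follows that
$$\varphi(P_\gamma)=\kappa_0P_{\gamma'},\qquad\varphi^\vee\theta_{\gamma'}\varphi=\ell\kappa_0^2\,\theta_\gamma.\tag{6.6}$$
In particular, $\deg\varphi$ is prime to $p$.

The kernels of $\varphi$ and $\varphi^\vee$ are étale. So each of the two polarized varieties can be defined over any algebraically closed subfield over which the other is defined. Their fields of moduli over $k$ thus have the same algebraic closure. By Step 4, this is $\overline{\gamma(F)}$, which has transcendence degree two.

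The variety $A_{\gamma'}$ is defined over the fraction field of $\gamma'(\mathcal O_{X,s})$. That field must therefore have transcendence degree two. So $\gamma'$ is injective on $\mathcal O_{X,s}$, and $\overline{\gamma'(F)}=\overline{\gamma(F)}$. The isogeny $\varphi$ is defined over this algebraically closed field.

**Step 6: the contradiction.** By Step 5, there is a smooth projective surface $X'$ with two generically finite morphisms $\pi,\pi':X'\to X$, induced by $\gamma$ and $\gamma'$, such that $\varphi$ is defined over $k(X')$.

Homomorphisms between generic fibres of semiabelian schemes extend over a normal base [FC, I.2.7]. Apply this to $\varphi$, and to the isogeny whose composite with $\varphi$ is $[\deg\varphi]$. As $p\nmid\deg\varphi$, the extension of $\varphi$ is an isomorphism on Lie algebras. Hence $\pi^*\omega\simeq\pi'^*\omega$. Since $\omega^2>0$, taking self-intersections gives $\deg\pi=\deg\pi'$.

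On the other hand, (6.6) gives
$$M_{X'}(\pi'^*P)=\ell\,M_{X'}(\pi^*P).$$
Intersect with $\pi^*\omega\simeq\pi'^*\omega$ and use (M3). We get $M\cdot\omega=\ell\,M\cdot\omega$, so $M\cdot\omega=0$. Since $M$ is nef and $\omega^2>0$, the Hodge index theorem gives $M\equiv0$. This contradicts Proposition 4.3. ∎

**Proof of Theorem D.** We may shrink $U$, extend its function field finitely, replace $P$ by a multiple, replace $A$ by $A_P$, and apply an isogeny. None of these affects the hypothesis or the conclusion. Over an algebraically closed field, every abelian variety is isogenous to a principally polarized one. We may therefore assume the hypotheses of Proposition 6.1. There is then no bad point, and Proposition 3.1 applies. ∎

## 7. Proofs of the main results

Homomorphisms and abelian subvarieties do not change under an extension of algebraically closed fields (Chow's theorem; see [Co, §3]). So, if $P$ descends, we may take $\psi$ to be an isogeny onto $A_P$. It spreads out over a dense open subset of a finite cover of $C$. On that subset, $P$ and $P_0$ have the same torsion parameters. In particular:

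$(*)$ *If $P$ is not torsion and descends to $\Omega$, then $\operatorname{Tor}(P)$ is finite.*

### Proof of Theorem A

*Necessity.* Suppose that $\operatorname{Tor}(P)$ is infinite and $P$ is not torsion. By $(*)$, $P$ does not descend to $\Omega$. So we may assume that $\dim A_P\ge2$, and we must prove that case 3 holds.

The data are defined over an algebraically closed subfield of finite transcendence degree over $\mathbb F_p$. Each locus $nP=0$ is finite, so every torsion parameter is defined over that subfield. We may thus assume that $\Omega$ has finite transcendence degree $d$. We use induction on $d$. For $d=0$, case 3 holds trivially.

For $d\ge1$, choose an algebraically closed subfield $k\subset\Omega$ with $\operatorname{trdeg}(\Omega/k)=1$. The data are defined over the function field $K\subset\Omega$ of a curve over $k$. Spread them out over a smooth surface with function field $K(C)$. The closures of the torsion parameters give infinitely many curves on which $P$ is torsion.

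By Theorem D, $P$ descends to $\overline{k(C_0)}$ for some curve $C_0/k$. This field is not contained in $\Omega$, so it meets $\Omega$ in $k$.

We may assume that $A_0$ and $P_0$ are defined over $C_0$. A finite cover of $C$ then maps rationally and dominantly to $(C_0)_\Omega$. Hence $P_0$ has infinitely many torsion parameters in $C_0(\Omega)$. They all lie in $C_0(k)$, because $P_0$ is not torsion. By induction, $P_0$ descends to $\overline{\mathbb F_p(\tau)}$ for some $\tau\in\overline{k(C_0)}\setminus k$. So does $P$, and $\tau\notin\Omega$.

*Sufficiency.* Case 1 is clear. In case 3, the pair $(A_0,P_0)$ is defined over a curve $C_0/\overline{\mathbb F}_p$, and a finite cover of $C$ dominates $(C_0)_\Omega$. Every point of $C_0(\overline{\mathbb F}_p)$ is a torsion parameter for $P_0$. So $\operatorname{Tor}(P)$ is infinite.

In case 2, pass to a finite cover and a multiple of $P$. We may then assume that $P$ is a section of the identity component of the Néron model of an elliptic curve, over the smooth completion of $C$. Its Néron–Tate height is positive by Lang–Néron. So the intersection number of $nP$ with the zero section tends to infinity with $n$.

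Take $n$ prime to $p$, and suppose that $nP(c)=0$. Let $n_c$ be the order of $P(c)$. Since $[n/n_c]$ is étale, $nP$ and $n_cP$ meet the zero section at $c$ with the same multiplicity. If there were only finitely many such $c$, the intersection numbers would be bounded for $p\nmid n$. Hence $\operatorname{Tor}(P)$ is infinite. ∎

### Proof of Theorem B

Suppose that $\hat h(P(c_i))\to0$ for distinct parameters $c_i$. We show that $\operatorname{Tor}(P)$ is infinite.

Canonical heights for different polarizations are comparable up to multiplicative constants. So we may pass to a finite cover, a multiple and an isogeny, and assume that $A=A_P$ is principally polarized. Let $P_1$ be the image of $P$ in an elliptic quotient. It is not torsion, and $\hat h(P_1(c_i))\to0$.

Over $\overline{\mathbb F_p(t)}$, points of height zero are torsion, by Northcott's theorem. If $P_1$ descended to $\Omega$, then $\hat h(P_1(c))$ would be a positive constant for almost all $c$. So $P_1$ does not descend to $\Omega$. By Theorem A, $\operatorname{Tor}(P_1)$ is infinite.

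Put $k=\overline{\mathbb F}_p$, and let the data be defined over $K=k(Y)$, where $Y$ is a smooth projective curve. After a further finite cover, choose a common model $X\to Y$ for $P$ and $P_1$, and a common $H$. If $Z$ is the closure of a parameter $c$, then up to a fixed normalization
$$\hat h(P(c))=\hat h_Z(P)/[K(c):K].$$
The degree $[K(c):K]$ is the intersection number of $Z$ with a fibre, so it is $O(H\cdot Z)$. The closures of the $c_i$ therefore satisfy the hypothesis of Proposition 2.2 for both sections.

By (M4), the nef class $M_X(P_1)$ is numerically nonzero. So $M_X(P_1)\cdot H>0$. Proposition 2.2 gives, on every iterated blow-up $X'$,
$$M_{X'}(P)\equiv r\,M_{X'}(P_1),\qquad r=\frac{M_X(P)\cdot H}{M_X(P_1)\cdot H}.$$

Given an irreducible curve $Z\not\subset D$, choose $X'$ such that the strict transform of $Z$ avoids the crossing points of the boundary. By Lemma 4.2 and (M1), $\hat h_Z(P)=r\,\hat h_Z(P_1)$. So $P(c)$ has height zero, and is therefore torsion, for almost every $c\in\operatorname{Tor}(P_1)$. ∎

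### Proof of Corollary C

If $\alpha,\beta\in\overline{\mathbb F}_p$, every $\lambda\in\overline{\mathbb F}_p\setminus\{0,1\}$ works.

For the converse, let $\mathcal E$ be the generic Legendre curve, and let $P_\alpha,P_\beta$ be the two points. At $\lambda=\alpha$ the reduction is good and $P_\alpha$ has order two. If $P_\alpha$ were torsion, then $2P_\alpha\ne0$ would have $p$-power order. The $j$-invariant would then be a $p$-th power in a separable extension of $\Omega(\lambda)$. This is impossible, because $dj/d\lambda\ne0$. The same argument applies to $P_\beta$.

There is a Galois automorphism fixing $P_\alpha$ and negating $P_\beta$. So the two points are linearly independent. As $\operatorname{End}\mathcal E=\mathbb Z$, the section $P=(P_\alpha,P_\beta)$ has $A_P=\mathcal E^2$.

If $\operatorname{Tor}(P)$ is infinite, Theorem A shows that $P$ descends to $E=\overline{\mathbb F_p(\tau)}$ with $\tau\notin\Omega$. Then $\mathcal E$ is isogenous to an elliptic curve over $E$. All finite subgroup schemes of that curve are defined over $E$, so $\lambda\in E$. Chow's theorem now gives $P\in\mathcal E^2(E)$. Hence $\alpha,\beta\in E\cap\Omega=\overline{\mathbb F}_p$. ∎
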